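\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\id{\mathrm{Id}}
\newcommand\rmi{\mathrm{i}}
\newcommand\eps{\varepsilon}
\newcommand\bfi[1]{{\bfseries\itshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\LARGE\textbf{Reflection obstruction to the integrability of Hamiltonian systems with Calogero--Moser potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study classical Hamiltonian systems whose potential is a sum of rational, trigonometric, hyperbolic or elliptic Calogero--Moser terms attached to an arbitrary finite set of directions. Such a system is known to be integrable when it comes from a reflection group. We prove the converse. If the system is Liouville integrable with meromorphic first integrals, then each indecomposable component of the potential is either invariant under the reflections in all its poles, or is a planar homogeneous potential of degree $-2$. Nothing is assumed about the form of the integrals. In particular, the deformed Calogero--Moser systems with unequal masses, which are integrable in quantum mechanics, are classically non-integrable for four or more particles. The proof uses non-linear monodromy and has a parallel in the method by which Duval and Maciejewski eliminated Jordan blocks.
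\end{abstract}

\section{Introduction}

\subsection{Olshanetsky and Perelomov systems}

Reflection groups give rise to integrable Hamiltonians of the form
\begin{equation}\label{eqH}
H(q,p)=\tfrac12(p,p)+V(q),\qquad q,p\in\C^n,
\end{equation}
where $(x,y)=\sum x_iy_i$. This goes back to Calogero~\cite{Cal}, Moser~\cite{Mos}, and Olshanetsky and Perelomov~\cite{OP}. For the general statement below, see \cite{Et,KS} in the first two cases and \cite{EFMV} in the third.

\begin{theorem}\label{known}
In each of the following cases, $H$ has $n$ independent commuting first integrals which are polynomial in $p$ and meromorphic in $q$.
\begin{enumerate}
\item $V=\sum_{a\in R}g_a(a,q)^{-2}$, where $R$ is the root system of a finite real reflection group $W$, and $a\mapsto g_a$ is $W$-invariant.
\item $V=\sum_{a\in R}g_a\sin^{-2}(a,q)$, where $R$ is a crystallographic root system, possibly non-reduced, and $a\mapsto g_a$ is invariant under its Weyl group.
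\item An irreducible finite real reflection group $W$ preserves a lattice $\Gamma\subset\C^n$ of rank $2n$, and $V$ is a $W$-invariant linear combination of the Weierstrass functions attached to the hypertori of $\C^n/\Gamma$ fixed by reflections of $W$.
\end{enumerate}
\end{theorem}

Potentials of this shape can be written for any finite set of vectors, and the converse problem is to decide whether integrability forces the presence of a reflection group. In quantum mechanics it does not. Chalykh, Feigin and Veselov~\cite{CFV1,CFV2} found integrable Schr\"odinger operators attached to non-Coxeter configurations, and Sergeev and Veselov~\cite{SV} enlarged their list. The classical counterparts of these operators are expected to be non-integrable, but we know of no proof.

The necessary conditions known to us concern integrals of a prescribed kind. Ochiai, Oshima and Sekiguchi~\cite{OOS}, see also \cite{Osh}, classify commuting families whose leading terms are the invariants of a classical Weyl group. The result closest to ours is due to Taniguchi~\cite{Tan}. For Schr\"odinger operators with inverse square poles on hyperplanes through the origin and generic couplings, he derives Weyl group symmetry from the existence of suitable commuting differential operators. The Morales--Ramis test for homogeneous potentials~\cite{MR} allows arbitrary meromorphic integrals, but it imposes no condition in degree $-2$, even in the presence of Jordan blocks~\cite{DM}. Higher variational equations in that degree are studied in~\cite{DM2}.

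\subsection{Reflection obstruction}

For a discrete subgroup $\Omega\subset\C$, let $\wp_\Omega(y)$ denote $y^{-2}$ if $\Omega=\{0\}$, the function $(\pi/\omega)^2\sin^{-2}(\pi y/\omega)$ if $\Omega=\Z\omega$, and the Weierstrass function if $\Omega$ has rank two. Let $A\subset\C^n$ be a finite set of pairwise non-proportional vectors with $(\alpha,\alpha)=1$. We assume that the scalar product is non-degenerate on the span of $A$, which is automatic for real vectors. A \bfi{Calogero--Moser potential} is a function
\begin{equation}\label{eqV}
V(q)=\sum_{\alpha\in A}v_\alpha\bigl((\alpha,q)\bigr),\qquad
v_\alpha(y)=\frac12\sum_{\omega\in\frac12\Omega_\alpha/\Omega_\alpha}
g_{\alpha,\omega}\,\wp_{\Omega_\alpha}(y-b_\alpha-\omega),
\end{equation}
with all $v_\alpha\neq0$. The groups $\Omega_\alpha$ and the complex numbers $b_\alpha$, $g_{\alpha,\omega}$ are arbitrary. Usually each $v_\alpha$ has one term. We allow half-periods in order to include the systems of type $BC_n$. Observe that $v_\alpha$ is even about each of its poles.

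A \bfi{wall} is a hyperplane $D=\{\ell_D=0\}$, where $\ell_D(q)=(\alpha,q)-b$, $\alpha\in A$, and $b$ is a pole of $v_\alpha$. It has a normal $\alpha_D=\alpha$, a reflection $s_D(q)=q-2\ell_D(q)\alpha_D$, and a coupling $g_D\ne0$ such that $V-g_D/(2\ell_D^2)$ has no pole along $D$. The family of walls is locally finite, and
\begin{equation}\label{eqgrad}
\operatorname{grad}V=-\sum_D g_D\,\ell_D^{-3}\,\alpha_D .
\end{equation}
On a compact set, this series converges normally once finitely many terms are removed.

Join $\alpha,\beta\in A$ when $(\alpha,\beta)\neq0$. The connected components $A_i$ of this graph span mutually orthogonal non-degenerate subspaces $E_i$. The corresponding partial sums $V_i$ of \eqref{eqV} are the \bfi{components} of $V$, and $\dim E_i$ is the \bfi{rank} of $V_i$. We call $V_i$
\begin{itemize}
\item \bfi{symmetric} if $V_i\circ s_D=V_i$ for every wall $D$ of $V_i$;
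\item \bfi{of Jacobi type} if it has rank two and all its walls contain a common affine subspace of codimension two.
\end{itemize}
Let $M$ be the set of $(q,p)\in\C^{2n}$ such that $q$ lies on no wall. We say that $H$ is \bfi{integrable} if it has $n$ functionally independent commuting first integrals which are meromorphic on $M$. They may have essential singularities on the walls and at infinity.

\begin{theorem}\label{main}
Let $V$ be a Calogero--Moser potential. Then $H$ is integrable if and only if every component of $V$ is symmetric or of Jacobi type.

A symmetric component of rank at least two is one of the potentials of Theorem~\ref{known}, up to a complex similarity and an additive constant.
\end{theorem}

For particles on a line, this gives the following statement.

\begin{corollary}\label{bodies}
Let $N\ge3$, and $N\geq4$ if $\Omega=\{0\}$. Consider
\[
H=\sum_{i=1}^N\frac{p_i^2}{2m_i}+\sum_{i<j}g_{ij}\,\wp_\Omega(x_i-x_j),
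\]
where the masses are positive or, more generally, all the numbers $m_i$, $m_i+m_j$ and $m_1+\dots+m_N$ are non-zero. Assume that the pairs with $g_{ij}\ne0$ form a connected graph on $\{1,\dots,N\}$. Then $H$ is integrable if and only if all the $m_i$ are equal and all the $g_{ij}$ are equal.
\end{corollary}

\begin{remark}
The scheme of the proof resembles that of Duval and Maciejewski \cite[Section 4]{DM}. They consider a triangular system whose diagonal block has a finite Galois group $G_1$. Its unipotent part is governed by primitive integrals. They show that one of these is not algebraic, in the dihedral case by the positivity of a definite integral, and then use the action of $G_1$ to exclude commutativity.

Here the triangular system is the expansion of the motion in powers of the coupling, and the group generated by the $s_D$ replaces $G_1$. A lack of symmetry produces a non-algebraic primitive integral, hence a monodromy map close to the identity. This map does not commute with its conjugate by a suitable reflection.

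Two ideas are borrowed. The use of branching in complex time is due to Kozlov and Ziglin~\cite{Koz,Zig}, and we control iterated commutators as Ghys does in~\cite{Gh}.
\end{remark}

\subsection{The small parameter and the equations near a wall}\label{secwall}

For $\eps>0$ put $H_\eps=\frac12(p,p)+\eps V$. Since $H_\eps(q,p)=\eps H(q,p/\sqrt\eps)$, the integrability of $H$ implies that of every $H_\eps$.

Fix a wall $D$, and write $\alpha=\alpha_D$, $g=g_D$. Choose orthonormal affine coordinates $(y,z)\in\C\times\C^{n-1}$ with $y=\ell_D$. Near a point of $D$ which is on no other wall,
\[
V=\frac{g}{2y^2}+U(y,z),\qquad U=U_++U_-,
\]
where $U_+$ and $U_-$ are holomorphic, and respectively even and odd in $y$. Thus $U_-=\frac12(V-V\circ s_D)$. If $V\circ s_D\neq V$, there are an integer $m\geq1$ and a meromorphic function $w\not\equiv0$ on $D$ such that
\begin{equation}\label{eqw}
U_-=y^{2m-1}w(z)+O(y^{2m+1}).
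\end{equation}

Along a solution with $H_\eps=E$, we set
\begin{equation}\label{eqe}
\xi=y^2,\qquad e=\dot y^2+\frac{\eps g}{y^2}=2E-(\dot z,\dot z)-2\eps U .
\end{equation}
As $\ddot y=\eps gy^{-3}-\eps U_y$, we obtain
\begin{gather}
\ddot z=-\eps U_z,\qquad \ddot\xi=2e-2\eps yU_y,\label{eqmotion}\\
\dot\xi^2=4(\xi e-\eps g).\label{eqconic}
\end{gather}
When $e$ is given by the last expression in \eqref{eqe}, the right hand sides of \eqref{eqmotion} have no pole on the wall.

\subsection{Plan of the paper}

Section~2 gives a necessary condition for integrability in terms of monodromy maps which tend to the identity with $\eps$. In Section~3 we compute two monodromy maps for each wall. In Section~4 we combine them and eliminate the components which are neither symmetric nor of Jacobi type. The remaining components are identified in Section~5. Section~6 contains the proof of Corollary~\ref{bodies} and examples.

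\section{Theory for monodromy maps close to the identity}

We denote by $X_h$ the Hamiltonian vector field of a function $h$.

\begin{definition}
An \bfi{admissible family} at $x\in M$ is a family of holomorphic symplectic maps $\varphi_\eps:B\to M$, $0<\eps<\eps_0$, on a fixed neighbourhood $B$ of $x$, such that:
\begin{enumerate}
\item the map $(\eps,x')\mapsto\varphi_\eps(x')$ is real analytic;
\item $F\circ\varphi_\eps=F$ for every first integral $F$ of $H_\eps$ meromorphic on $M$;
\item as $\eps\to0$, $\varphi_\eps$ converges uniformly to a map $\varphi:B\to M$.
\end{enumerate}
We then call $\varphi$ a \bfi{limit} at $x$. A function $h$ holomorphic near $x$ is a \bfi{generator} at $x$ if some admissible family has the form
\[
\varphi_\eps=\id+\eps^\nu\bigl(X_h+o(1)\bigr),\qquad \nu>0,
\]
uniformly near $x$.
\end{definition}

The criterion which we shall use reads as follows.

\begin{theorem}\label{criterion}
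Let $a_0$ and $b_0$ be generators at the same point, and put
\begin{equation}\label{eqab}
a_{j+1}=\{a_j,\{a_j,b_j\}\},\qquad b_{j+1}=\{b_j,\{a_j,b_j\}\}.
\end{equation}
If $H$ is integrable, then $a_j$ is constant for some $j$.
\end{theorem}

A meromorphic integral of $H_\eps$ need not have an asymptotic expansion as $\eps\to0$. We shall therefore fix $\eps$, and approach the identity by taking commutators. Two lemmas prepare this argument.

\subsection{Conjugates and commutators}

\begin{lemma}\label{conj}
Let $\varphi$ be a limit at $x$.
\begin{enumerate}
\item If $\psi$ is a limit at $\varphi(x)$, then $\psi\circ\varphi$ is a limit at $x$.
\item If $h$ is a generator at $\varphi(x)$, then $h\circ\varphi$ is a generator at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compose the two families on a smaller neighbourhood.

(2) By the Cauchy inequalities, $\varphi_\eps\to\varphi$ with all derivatives near $x$. So $\varphi$ is symplectic, and for small $\eps$ the local inverses $\varphi_\eps^{-1}$ exist on a fixed neighbourhood of $\varphi(x)$. They form an admissible family. If $f_\eps=\id+\eps^\nu(X_h+o(1))$, Taylor's formula gives
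\[
\varphi_\eps^{-1}f_\eps\varphi_\eps=\id+\eps^\nu\bigl((d\varphi)^{-1}(X_h\circ\varphi)+o(1)\bigr)
=\id+\eps^\nu\bigl(X_{h\circ\varphi}+o(1)\bigr).\qedhere
\]
\end{proof}

Let $B_R$ be the Hermitian ball of radius $R$ about $x$. We put $\|f\|_R=\sup_{B_R}|f-\id|$ and $[f,g]=f^{-1}g^{-1}fg$. The following estimate is of the type used in \cite{Gh}.

\begin{lemma}\label{comm}
Let $0<\delta<R$, and let $f,g$ be holomorphic on $B_R$ with $\|f\|_R,\|g\|_R\le\delta/8$. Then $[f,g]$ is defined on $B_{R-\delta}$, and
\[
\|[f,g]\|_{R-\delta}\le\frac8\delta\,\|f\|_R\,\|g\|_R .
\]
If $f=\id+\eps^\nu(X_a+o(1))$ and $g=\id+\eps^{\nu'}(X_b+o(1))$ uniformly on $B_R$, with $X_a$ and $X_b$ bounded, then $[f,g]=\id\pm\eps^{\nu+\nu'}(X_{\{a,b\}}+o(1))$ uniformly on $B_{R-\delta}$.
\end{lemma}

\begin{proof}
Write $f=\id+\hat f$ and $g=\id+\hat g$. On $B_{R-\delta/2}$, the derivative of $\hat f$ has norm at most $2\|f\|_R/\delta\le1/4$. By the contraction principle, $f^{-1}$ is defined on $B_{R-5\delta/8}$, moves points by at most $\delta/8$, and is $4/3$-Lipschitz. The same holds for $g$. On $B_{R-\delta}$ we have
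\begin{gather*}
fg-gf=(\hat f\circ g-\hat f)-(\hat g\circ f-\hat g),\\
[f,g]-\id=f^{-1}g^{-1}(fg)-f^{-1}g^{-1}(gf).
\end{gather*}
The first expression is bounded by $4\|f\|_R\|g\|_R/\delta$, and the estimate follows because $4(4/3)^2<8$. Under the last assumption, it equals
\[
\eps^{\nu+\nu'}\bigl(dX_a\cdot X_b-dX_b\cdot X_a+o(1)\bigr),
\]
while the derivative of $f^{-1}g^{-1}$ tends to the identity.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Suppose that $H$ is integrable and that no $a_j$ is constant. Let $f_0$, $g_0$ be admissible families with generators $a_0$, $b_0$, defined near the closure of a ball $B_R$. Omitting the index $\eps$, we set
\[
f_{j+1}=[f_j,[f_j,g_j]],\qquad g_{j+1}=[g_j,[f_j,g_j]].
\]

\noindent\textit{First step.} Put $\delta_j=2^{-j-3}R$, $R_0=R$ and $R_{j+1}=R_j-2\delta_j$, so that $R_j>R/2$. Let $\eta_j=\max(\|f_j\|_{R_j},\|g_j\|_{R_j})$, and choose $\eps_1$ such that $\eta_0\le\delta_0/16$ for $0<\eps<\eps_1$. If $\eta_j\le\delta_j/16$, two applications of Lemma~\ref{comm} give
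\[
\|[f_j,g_j]\|_{R_j-\delta_j}\le\eta_j/2,\qquad \eta_{j+1}\le\eta_j/4\le\delta_{j+1}/16 .
\]
Hence, for every $\eps\in(0,\eps_1)$, all the maps $f_j$, $g_j$ are defined on $B_{R/2}$ and tend uniformly to $\id$ as $j\to\infty$. They are symplectic, preserve the integrals of $H_\eps$, and are real analytic in $\eps$.

\smallskip
\noindent\textit{Second step.} For fixed $j$, Lemma~\ref{comm} gives $f_j=\id\pm\eps^{\nu_j}(X_{a_j}+o(1))$ as $\eps\to0$. Take $x_j\in B_{R/2}$ with $X_{a_j}(x_j)\ne0$. The analytic function $\eps\mapsto f_j(x_j)-x_j$ does not vanish identically on $(0,\eps_1)$, so it has at most countably many zeros. We can thus fix $\eps\in(0,\eps_1)$ such that $f_j\neq\id$ for all $j$.

\smallskip
\noindent\textit{Third step.} Let $F=(F_1,\dots,F_n)$ be independent commuting integrals of $H_\eps$. Choose a point of $B_{R/2}$ at which they are holomorphic with independent differentials. Near this point they extend to canonical coordinates $(F,\theta)$, ranging over a polydisc. For large $j$, the maps $f_j$ and $g_j$ send a fixed smaller polydisc into this one. They preserve $F$ and the symplectic form, hence also the fields $\partial/\partial\theta_i$. So both have the form
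\[
(F,\theta)\longmapsto(F,\theta+c(F)).
\]
For large $j$ they therefore commute near the chosen point. By analytic continuation $[f_j,g_j]=\id$, and then $f_{j+1}=\id$. This contradicts the second step.\qed

\section{Monodromy maps attached to a wall}

Let $G$ be the group generated by all the reflections $s_D$. It is countable. It acts symplectically on $\C^{2n}$, by its affine action on $q$ and its linear action on $p$, and it commutes with the free flow $\Phi^t(q,p)=(q+tp,p)$.

A point $(q,p)\in M$ is \bfi{regular} if $(\alpha,p)\ne0$ for all $\alpha\in A$, and no point of the line $q+\C p$ lies on two walls. It is \bfi{generic} if all its images under $G$ are regular. Generic points exist, because only countably many algebraic hypersurfaces are excluded. The free motion meets the wall $D$ at the time
\[
T(q,p)=-\ell_D(q)/(\alpha_D,p).
\]

\begin{theorem}\label{mono}
Let $x$ be a generic point.
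\begin{enumerate}
\item Every element of $G$ is a limit at $x$.
\item Let $D$ be a wall with $V\circ s_D\neq V$, and let $m$, $w$ be given by \eqref{eqw}. Then
\begin{equation}\label{eqh}
h_D(q,p)=2\pi\rmi\,c_m\,g_D^m\,\frac{w(q+Tp)}{(\alpha_D,p)^{2m+1}}
\end{equation}
is a generator at $x$, where
\begin{equation}\label{eqcm}
c_m=\binom{m-1/2}{m}=\frac1\pi\int_{-1}^1(1-t^2)^{m-1/2}\,dt>0 .
\end{equation}
\end{enumerate}
\end{theorem}

Both statements can be guessed from the case $U=0$. There the motion is described by a conic $y^2=e(t-t_0)^2+\eps g/e$, so $y$ has two branch points close to each other. A path which passes between them reflects the motion. A loop around both of them changes the primitive integral $\int y^{2m-1}dt$ by a non-zero multiple of \eqref{eqcm}, so this integral is not algebraic.

\subsection{Setting and notations}\label{secset}

We use the coordinates of Section~\ref{secwall} and write $p_y=(\alpha,p)$. Let $\mathcal P$ be a closed polydisc centred at a point of $D$ and meeting no other wall. In the next two lemmas, $x=(q,p)\in M$ satisfies the following assumption.
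\begin{quote}
$(*)$ We have $p_y\neq0$, and there is an open disc $\Delta$, centred at $T(x)$ and containing $0$, such that $q+tp$ is interior to $\mathcal P$ for all $t\in\overline\Delta$.
\end{quote}
The initial point, taken at $t=0$, varies in a small ball about $x$, and all the estimates are uniform on this ball.

Our maps are obtained by continuing the solutions of $H_\eps$ along a path in the $t$-plane which has fixed end points and depends continuously on the initial point. A small deformation of the path does not change the continuation. Locally, such a map is therefore the flow along a fixed path. Hence it is holomorphic in $\eps$ and in the initial point, it is symplectic, and it preserves the meromorphic first integrals. Only its existence and its behaviour as $\eps\to0$ need a proof.

\subsection{Passing between the branch points}

\begin{lemma}\label{reflect}
Under assumption $(*)$, the reflection $s_D$ is a limit at $x$.
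\end{lemma}

\begin{proof}
Put $\vartheta=\sqrt g/p_y^2$. Choose $\rho>0$ such that the segment
\[
t=T+\vartheta r,\qquad -\rho\le r\le\rho,
\]
lies in $\Delta$. Our path consists of an arc in $\Delta\setminus\{T\}$ from $0$ to $T-\vartheta\rho$, this segment, and an arc in $\Delta\setminus\{T\}$ back to $0$.

On the first arc, the solution differs from the free one by $O(\eps)$. On the segment, as long as the solution exists and stays in $\mathcal P$, equations \eqref{eqe} and \eqref{eqmotion} show that $z$ and $\dot z$ differ from their free values by $O(\eps)$, and then that
\[
e=p_y^2+O(\eps),\qquad \dot\xi=2p_y^2(t-T)+O(\eps)=2\sqrt g\,r+O(\eps).
\]
Since $2\eps|r|\le\sqrt\eps\,(r^2+\eps)$, identity \eqref{eqconic} gives
\[
\xi=\frac{\dot\xi^2/4+\eps g}{e}=p_y^2\vartheta^2(r^2+\eps)\bigl(1+O(\sqrt\eps)\bigr).
\]
So, for a fixed small $\eps>0$, $y$ stays away from zero, $\dot y=\dot\xi/(2y)$ stays bounded, and $(y,z)$ stays in a compact subset of the interior of $\mathcal P$. Consequently the solution exists on the whole segment.

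At $r=-\rho$ we have $y=-p_y\vartheta\rho+O(\eps)$. By continuity,
\[
y=-p_y\vartheta\sqrt{r^2+\eps}\,\bigl(1+O(\sqrt\eps)\bigr)
\]
on the segment, with the positive square root. At $r=\rho$ this yields
\[
y=-p_y(t-T)+O(\sqrt\eps),\qquad \dot y=-p_y+O(\sqrt\eps).
\]
Up to $O(\sqrt\eps)$, these are the values for the reflected free motion. That motion stays in $\mathcal P\setminus D$ along the last arc, so the resulting map is $s_D+O(\sqrt\eps)$.
\end{proof}

\subsection{From a primitive integral to a generator}

\begin{lemma}\label{loop}
Under assumption $(*)$, if $V\circ s_D\ne V$, then $h_D$ is a generator at $x$.
\end{lemma}

\begin{proof}
Let $C$ be the positively oriented circle through $0$ with centre $T(x)$. For $0\le\mu\le1$, replace $U$ by $U_++\mu U_-$, and let $f_{\eps,\mu}$ be the flow along $C$. The free motion avoids the walls along $C$. So the solution is holomorphic in $\eps$ near $0$, in $\mu$, and in the initial point, and $f_{0,\mu}=\id$. Along $C$ we expand
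\[
\xi=\sum_{j\ge0}\eps^j\xi_j,\qquad z=\sum_{j\geq0}\eps^jz_j,\qquad
\xi_0=p_y^2\tau^2,\qquad \tau=t-T .
\]
Since $y$ is close to $p_y\tau$, we have
\begin{equation}\label{eqbinom}
y^{2m-1}=\sum_{l\ge0}\binom{m-1/2}{l}(p_y\tau)^{2m-1-2l}\,(\eps\xi_1+\eps^2\xi_2+\cdots)^l .
\end{equation}

\noindent\textit{First step.} We claim that $\xi_j$ and $z_j$ extend holomorphically to $\Delta$ for $j\le m$, and for all $j$ if $\mu=0$.

This is clear for $j=0$. Assume it up to the order $j$, where $j\le m-1$ or $\mu=0$. By \eqref{eqw}, each of $U$, $yU_y$ and $U_z$ has the form
\[
P(\xi,z)+\mu\,y^{2m-1}Q(\xi,z)
\]
with $P$ and $Q$ holomorphic. The terms of \eqref{eqbinom} with $l\leq m-1$ contain no negative power of $\tau$. Hence the coefficients of $\eps^0,\dots,\eps^j$ in $U$, $yU_y$ and $U_z$ are holomorphic on $\Delta$. By \eqref{eqe} and \eqref{eqmotion}, so is $z_{j+1}$, and then so is $\xi_{j+1}$. This proves the claim.

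For $\mu=0$, it follows that $\xi$, $z$ and their derivatives return to their initial values along $C$. So do $y$ and $\dot y$, because $y$ stays close to $p_y\tau$. Thus $f_{\eps,0}=\id$.

\smallskip
\noindent\textit{Second step.} We compute the period of $\int U_-\,dt$. By \eqref{eqe}, $e=p_y^2+\eps e_1+\cdots$, with $e_1$ holomorphic on $\Delta$. The coefficient of $\eps$ in \eqref{eqconic} is
\[
2\dot\xi_0\dot\xi_1=4(\xi_0e_1+p_y^2\xi_1-g).
\]
At $\tau=0$ this gives $\xi_1(T)=g/p_y^2$.

Write $U_-=y^{2m-1}Q(\xi,z)$, so that $Q(0,z)=w(z)$. By the first step and \eqref{eqbinom}, the coefficients of $\eps^0,\dots,\eps^{m-1}$ in $U_-$ are holomorphic on $\Delta$. The coefficient of $\eps^m$ is the sum of a holomorphic function and of
\[
\frac{c_m\,\xi_1^m\,Q(\xi_0,z_0)}{p_y\tau}.
\]
The residue theorem now gives
\[
I_{\eps,\mu}:=\oint_CU_-\,dt=\eps^m h_D+O(\eps^{m+1}),
\]
uniformly in $\mu$. As $I_{\eps,\mu}$ is holomorphic in the initial point, this expansion can be differentiated with respect to that point.

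\smallskip
\noindent\textit{Third step.} The derivative of the Hamiltonian with respect to $\mu$ is $\eps U_-$. Since the flow is symplectic, variation of constants gives
\[
\frac{\partial f_{\eps,\mu}}{\partial\mu}=df_{\eps,\mu}\cdot X_{\eps I_{\eps,\mu}}
=\eps^{m+1}X_{h_D}+O(\eps^{m+2}).
\]
Integrating from $\mu=0$ to $\mu=1$, we get $f_{\eps,1}=\id+\eps^{m+1}X_{h_D}+O(\eps^{m+2})$.
\end{proof}

\begin{remark}
The vanishing of odd normal derivatives of $U$ on $D$ is the locus condition of~\cite{CFV2}. In that quantum setting, the coupling takes special values and only finitely many derivatives have to vanish. By Lemma~\ref{loop}, the classical monodromy detects a non-zero odd derivative of any order, whatever the coupling.
\end{remark}

\subsection{Proof of Theorem \ref{mono}}

The free motion from a regular point $x$ meets the walls at a closed discrete set of times. If $\Phi^t(x)\in M$, we can join $0$ to $t$ by a path avoiding this set. The flow of $H_\eps$ along this path shows that $\Phi^t$ is a limit at $x$. Likewise, $\Phi^{-t}$ is a limit at $\Phi^t(x)$.

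Now let $x$ be generic and let $D$ be a wall. For $t\neq T(x)$ close to $T(x)$, the point $\Phi^t(x)$ satisfies $(*)$. We have
\[
s_D=\Phi^{-t}\circ s_D\circ\Phi^t,\qquad h_D\circ\Phi^t=h_D ,
\]
and $s_D(x)$ is regular. So Lemmas~\ref{conj}, \ref{reflect} and~\ref{loop} prove point 2, and point 1 for $s_D$. The set of generic points is $G$-invariant, hence point 1 follows by composition.\qed

\section{Elimination of the non-symmetric components}

This section proves the necessity in Theorem~\ref{main}.

\begin{theorem}\label{elim}
If a component of $V$ is neither symmetric nor of Jacobi type, then $H$ is not integrable.
\end{theorem}

We fix such a component $V_i$ and a wall $D$ of $V_i$ with $V_i\circ s_D\neq V_i$. The other components are invariant under $s_D$, so $V\circ s_D\ne V$. We keep the notations $\alpha$, $m$, $w$, $T$ attached to $D$, and we put $k=2m+1$. We look for a reflection $\sigma\in G$ such that $h_D$ and $h_D\circ\sigma$ violate Theorem~\ref{criterion}.

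\subsection{The poles of $w$}

\begin{lemma}\label{pole}
There is a wall $D'$, whose normal $\beta$ is neither proportional nor orthogonal to $\alpha$, such that $w$ has a pole of order exactly $k$ along $\Lambda=D\cap D'$.
\end{lemma}

\begin{proof}
The term $v_\alpha$ is even about $D$, so it does not contribute to $U_-$. Differentiating the other terms of \eqref{eqgrad}, we find on $D$
\[
w=-m\sum_{D'}g_{D'}\,(\alpha,\alpha_{D'})^{2m-1}\,\ell_{D'}^{-k},
\]
where $D'$ runs over the walls not parallel to $D$. The series converges absolutely, so we may group its terms according to the hyperplane $D\cap D'$ of $D$. These hyperplanes form a locally finite family. Each group is finite, and its terms are proportional on $D$. Since $w\not\equiv0$, some group has a non-zero sum, and we take for $D'$ a wall giving a non-zero term of this group.
\end{proof}

We fix $D'$, $\beta$ and $\Lambda$, and denote by $\Pi$ the plane spanned by $\alpha$ and $\beta$.

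\subsection{Choice of the reflection}

A \bfi{mirror} is the image of a wall under an element of $G$. The reflection in a mirror belongs to $G$. A vector $\delta$ is \bfi{isotropic} if $(\delta,\delta)=0$.

\begin{lemma}\label{mirror}
There is a mirror $K$, with unit normal $\gamma$, such that $\Lambda\not\subset K$, $(\alpha,\gamma)\neq0$, and the line $\Pi\cap\gamma^\perp$ is not isotropic.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of mirrors which do not contain $\Lambda$ and whose normal $\gamma$ is not orthogonal to $\Pi$. For $K\in\mathcal K$, let $L_K$ be the line $\Pi\cap\gamma^\perp$.

Suppose that $\mathcal K$ is empty. Then each wall of $V_i$ either contains $\Lambda$, and so has its normal in $\Pi$, or has its normal in $\Pi^\perp$. As $A_i$ is connected, the second case does not occur. So $V_i$ is of Jacobi type, contrary to our assumption. Hence $\mathcal K\neq\emptyset$.

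It is enough to find $K\in\mathcal K$ with $L_K$ not isotropic. Indeed, the condition $(\alpha,\gamma)\ne0$ means that $L_K\neq\C\alpha$. If $L_K=\C\alpha$, we replace $K$ by $s_{D'}(K)\in\mathcal K$. Its line is spanned by the unit vector $\alpha-2(\alpha,\beta)\beta$, which is not proportional to $\alpha$. When $A$ is real, this finishes the proof.

In general, suppose that all the lines $L_K$ are isotropic. There are two cases.

a) \textit{The plane $\Pi$ is degenerate.} Its only isotropic line is its radical $L$. Every vector of $A$ lies in $\Pi$, or lies in $\Pi^\perp$, or is the normal of an element of $\mathcal K$. In each case it is orthogonal to $L$. This is impossible, since the span of $A$ is non-degenerate.

b) \textit{The plane $\Pi$ is non-degenerate.} Then $L_K$ is isotropic if and only if the orthogonal projection $\gamma_0$ of $\gamma$ on $\Pi$ is isotropic. Fix $K\in\mathcal K$. We have $\gamma_0\ne0$, $L_K=\C\gamma_0$ and $\gamma\notin\Pi$. Since $\alpha$ is not isotropic, $(\alpha,\gamma)=(\alpha,\gamma_0)\neq0$.

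The reflection in $K$ sends $D$ to a mirror with normal $\alpha-2(\alpha,\gamma)\gamma\notin\Pi$. The projection of this normal is the non-zero vector $\alpha-2(\alpha,\gamma_0)\gamma_0$. So this mirror belongs to $\mathcal K$, and the projection is isotropic, that is, $4(\alpha,\gamma_0)^2=1$. The same argument for $D'$ gives $4(\beta,\gamma_0)^2=1$. For a suitable sign, $\alpha\mp\beta$ is then orthogonal to $\gamma_0$, so $\pm\beta=\alpha-c\gamma_0$ with $c\in\C$. Taking squares we get $c(\alpha,\gamma_0)=0$. Hence $\beta=\pm\alpha$, a contradiction.
\end{proof}

\subsection{Computation of the brackets}

Let $K=\{\ell_K=0\}$ be given by Lemma~\ref{mirror}, with $\operatorname{grad}\ell_K=\gamma$, and let $\sigma\in G$ be the reflection in $K$. The functions
\[
a_0=h_D,\qquad b_0=h_D\circ\sigma
\]
are meromorphic on the complement $\mathcal O\subset\C^{2n}$ of the hyperplane $(\alpha,p)=0$ and of its image under $\sigma$. So are the functions $a_j$, $b_j$ defined by \eqref{eqab}.

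\begin{lemma}\label{brackets}
None of the functions $a_j$ is constant.
\end{lemma}

\begin{proof}
Let $\delta$ span $\Pi\cap\gamma^\perp$, and let $\lambda(q)$ be the affine function with gradient $\delta$ which vanishes on $\Lambda$. As $\delta$ is not proportional to $\alpha$, the equation of $\Lambda$ in $D$ is $\lambda=0$. By Lemma~\ref{pole}, we can choose $q_0\in\Lambda\setminus K$ at which the function $\lambda^kw$ on $D$ is holomorphic and non-zero.

We work near the point $x_0=(q_0,\gamma)$. Its image is
\[
\sigma(x_0)=(q_0-2\ell_K(q_0)\gamma,\,-\gamma),
\]
and $x_0\in\mathcal O$ because $(\alpha,\gamma)\ne0$. The free motions from $x_0$ and from $\sigma(x_0)$ both meet $D$ at $q_0$, at the respective times
\[
T(x_0)=0,\qquad T(\sigma(x_0))=-2\ell_K(q_0)\neq0 .
\]
The functions $\lambda(q)$ and $(\delta,p)$ are $\sigma$-invariant and vanish at $x_0$. We put
\[
u=\lambda(q+Tp)=\lambda(q)+T\cdot(\delta,p),\qquad
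v=u\circ\sigma=\lambda(q)+(T\circ\sigma)\cdot(\delta,p).
\]
Then $u(x_0)=v(x_0)=0$. Since $\{\lambda(q),(\delta,p)\}=(\delta,\delta)$, we have
\begin{equation}\label{equv}
\{u,v\}(x_0)=-2\ell_K(q_0)\,(\delta,\delta)\neq0 .
\end{equation}

Say that a function $f$ has \textit{type} $(r,s)$ if $u^rv^sf$ is holomorphic and non-zero at $x_0$. By \eqref{eqh} and \eqref{eqcm}, $a_0$ has type $(k,0)$ and $b_0$ has type $(0,k)$. If $f$ and $f'$ have types $(r,s)$ and $(r',s')$, then
\[
\frac{\{f,f'\}}{ff'}=(rs'-sr')\frac{\{u,v\}}{uv}+\frac{P}{u}+\frac{Q}{v},
\]
with $P$ and $Q$ holomorphic at $x_0$. By \eqref{equv}, if $rs'\neq sr'$, then $\{f,f'\}$ has type $(r+r'+1,\,s+s'+1)$.

Assume that $a_j$ and $b_j$ have types $(r,s)$ and $(s,r)$, with $r>s\ge0$. As $r^2\ne s^2$, their bracket has type $(c,c)$, where $c=r+s+1$. As $c(r-s)\neq0$, the functions $a_{j+1}$ and $b_{j+1}$ have types
\[
(r+c+1,\,s+c+1)\quad\text{and}\quad(s+c+1,\,r+c+1).
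\]
By induction, every $a_j$ has a pole along $u=0$.
\end{proof}

\subsection{Proof of Theorem \ref{elim}}

Let $x$ be a generic point. Then $x\in\mathcal O$, and $\sigma(x)$ is generic too. By Theorem~\ref{mono}, $h_D$ is a generator at $x$ and at $\sigma(x)$, and $\sigma$ is a limit at $x$. By Lemma~\ref{conj}, both $a_0$ and $b_0$ are generators at $x$. Since $\mathcal O$ is connected, Lemma~\ref{brackets} shows that no $a_j$ is constant near $x$. By Theorem~\ref{criterion}, $H$ is not integrable.\qed

\section{Symmetric components and components of Jacobi type}

The system is the product of the systems defined by the $V_i$ on the spaces $E_i$, and of a free motion. To finish the proof of Theorem~\ref{main}, we may therefore assume that $V$ has one component, of rank $n$. For $n=1$ the integrability is trivial.

\subsection{Components of Jacobi type}

Here $n=2$, and we place the origin at the common point of the walls. Each $v_\alpha$ has only one pole, so $V$ is homogeneous of degree $-2$. The system has Jacobi's first integral
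\[
J=(q_1p_2-q_2p_1)^2+2(q,q)V(q),
\]
which is independent of $H$.

\subsection{Symmetric components}

Let $n\geq2$, and let $W$ be the group of linear parts of $G$. It permutes the finite spanning set $\pm A$, so it is finite. A $W$-invariant subspace either contains a given $\alpha\in A$ or is orthogonal to it. As $A$ is connected, $W$ is irreducible.

A finite subgroup of $\mathrm O(n,\C)$ is conjugate to a subgroup of $\mathrm O(n,\R)$. So we may assume that $W$ is a real reflection group, with the system of unit roots $\pm A$. Choose one wall for each simple root, and place the origin at the intersection of these $n$ walls. Their reflections generate $W$. Hence $G=W\ltimes\Gamma$, where $\Gamma$ is the group of translations in $G$.

The group $\Gamma$ preserves the locally finite family of walls, whose normals span $\C^n$, so it is discrete. Its real span is a real $W$-submodule of $\R^n\oplus\rmi\R^n$. Since $\R^n$ is absolutely irreducible, this span is $\{0\}$, or $c\,\R^n$ with $c\in\C^\star$, or $\C^n$. The couplings are $G$-invariant, and by \eqref{eqgrad} the walls and the couplings determine $V$ up to a constant. This leaves three cases.
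\begin{itemize}
\item If $\Gamma=\{0\}$, all the walls contain the origin, and we are in case 1 of Theorem~\ref{known}.
\item If $\Gamma$ has rank $n$, then after a dilation $G$ is a real affine Weyl group, and the walls are its mirrors. We are in case 2, possibly with a root system of type $BC_n$.
\item If $\Gamma$ has rank $2n$, then $V$ is a $W$-invariant function on $\C^n/\Gamma$, and each wall projects onto a hypertorus fixed by a reflection of $W$. We are in case 3.
\end{itemize}

\paragraph{Conclusion.} All these systems are integrable by Theorem~\ref{known}. Together with Theorem~\ref{elim}, this proves Theorem~\ref{main}.

\section{Applications of Theorem \ref{main}}

\subsection{Particles on a line}

\begin{proof}[Proof of Corollary \ref{bodies}]
The condition is sufficient by Theorem~\ref{known}. For the converse, put $q_i=\sqrt{m_i}\,x_i$. Then $x_i-x_j=(a_{ij},q)$, where, in the standard basis $(e_i)$,
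\[
a_{ij}=\frac{e_i}{\sqrt{m_i}}-\frac{e_j}{\sqrt{m_j}},\qquad
(a_{ij},a_{ij})=\frac1{m_i}+\frac1{m_j}\neq0,\qquad
(a_{ij},a_{il})=\frac1{m_i}\ne0
\]
for distinct $i,j,l$. The vectors $a_{ij}$ attached to the edges of the graph span the orthogonal complement of $(\sqrt{m_1},\dots,\sqrt{m_N})$. This space is non-degenerate because $\sum m_i\ne0$. So $V$ is a Calogero--Moser potential with one component, of rank $N-1$. It is not of Jacobi type, since either $N-1\geq3$ or it has parallel walls. If $H$ is integrable, $V$ is therefore symmetric.

Let $\{i,j\}$ and $\{i,l\}$ be two edges. The reflection in the wall $x_i=x_j$ sends $a_{il}$ to
\[
a_{il}-\frac{2m_j}{m_i+m_j}\,a_{ij},
\]
which must be normal to a wall. In the plane of $a_{ij}$ and $a_{il}$, the only possible normal directions are those of $a_{ij}$, $a_{il}$ and $a_{jl}=a_{il}-a_{ij}$. Hence $\{j,l\}$ is an edge and $m_i=m_j$. Being connected, the graph is then complete, and all the masses are equal. The reflections in the walls $x_i=x_j$ are now the transpositions of the particles, so all the $g_{ij}$ are equal.
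\end{proof}

For example, the open chain of $N\geq4$ equal masses with inverse square interaction between neighbours is not integrable, although its walls generate a finite reflection group.

\subsection{Deformed Calogero--Moser systems}

Chalykh, Feigin and Veselov~\cite{CFV1} proved the quantum integrability of $-\frac12\Delta+V$, where $\Delta$ is the Laplacian and
\[
V=\sum_{1\le i<j<N}\frac{\kappa(\kappa+1)}{(q_i-q_j)^2}
+\sum_{1\le i<N}\frac{\kappa+1}{(q_i-\sqrt\kappa\,q_N)^2}.
\]
This potential describes $N$ particles with masses $1,\dots,1,1/\kappa$. Let $\kappa>0$ and $\kappa\neq1$. By Corollary~\ref{bodies}, the classical Hamiltonian with this potential is not integrable for any $N\geq4$. For $N=3$ it is of Jacobi type, hence integrable. Its trigonometric, hyperbolic and elliptic versions are not integrable for any $N\ge3$. The corollary applies in the same way to the systems of type $A$ in \cite{SV}, which have two groups of particles of different masses.

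\begin{remark}
Adding to $V$ an entire $G$-invariant function changes neither the walls nor the odd parts $U_-$. So Theorem~\ref{elim} holds, with the same proof, after such an addition. In particular, a harmonic term $\frac12\omega^2(q,q)$ does not restore the integrability of the above rational systems.
\end{remark}

\end{document}
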